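\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{exmp}[thm]{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\gtop}{g_4^{\mathrm{top}}}
\DeclareMathOperator{\bl}{Bl}
\DeclareMathOperator{\ext}{Ext}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\sign}{sign}

\begin{document}

\title{The optimal Blanchfield bound for the Gordian distance}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the best lower bound for the Gordian distance of two knots that depends only on their Blanchfield pairings.
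It requires no assumption on the Alexander polynomials, it dominates the bounds of Friedl, Kitayama and Suzuki, and it is given, with an error of at most one, by signatures and numbers of generators.
As a consequence, the topological four-genus of every torus knot is half of its maximal Levine--Tristram signature.
\end{abstract}

\maketitle

\section{Introduction}

This paper strengthens the lower bound for the Gordian distance due to Friedl, Kitayama and Suzuki~\cite{FKS22} in three ways.
We remove its coprimality hypothesis, we prove that no invariant of the Blanchfield pairings can improve the resulting bound, and we evaluate that bound up to an error of one.

\subsection*{Blanchfield pairings and Gordian distance}

For oriented knots $J, K \subset S^3$, the \textit{Gordian distance} $d(J,K)$ is the length of a shortest sequence of crossing changes from $J$ to $K$.
Let $\Lambda = \Z[t^{\pm 1}]$, with $\bar t = t^{-1}$, and write $\Delta_J$ and $\bl_J$ for the Alexander polynomial and the Blanchfield pairing of $J$.
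If $-J$ is the reversed mirror image, then $\bl_{-J \sharp K} \cong -\bl_J \oplus \bl_K$.

Let $R$ be a domain with involution and with field of fractions $Q$.
A hermitian $N \times N$ matrix $A$ over $R$ with $\det A \neq 0$ \textit{presents} any pairing isometric to
\[ \lambda(A) \colon R^N/AR^N \times R^N/AR^N \to Q/R, \quad (v,w) \mapsto v^* A^{-1} w, \]
where $v^* = \bar v^T$.
Following \cite{FKS22}, a homomorphism $\varphi \colon \Lambda \to R$ of rings with involution is \textit{admissible} if $\varphi(t) \neq 1$ and $R$ is a Noetherian unique factorization domain over which duals of finitely generated modules are free.
For a pairing $c$ over $R$, let $n_\varphi(c)$ be the least size of a matrix which presents $c$ and which, modulo $\varphi(t)-1$, is congruent to a diagonal matrix with diagonal entries $\pm 1$.
For $\varphi = \mathrm{id}$ we write $n(c)$.
Let $\bl_{J,\varphi}$ be the Blanchfield pairing with coefficients in $R$.
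Then \cite[Theorem 1.1]{FKS22} says that, when $\varphi(\Delta_J\Delta_K) \neq 0$,
\begin{equation} \label{eq_fks}
\varphi(\Delta_J) R + \varphi(\Delta_K) R = R \quad \Longrightarrow \quad d(J,K) \geq n_\varphi(\bl_{-J \sharp K, \varphi}).
\end{equation}

The case $J = K$ shows that the hypothesis cannot simply be dropped.
We replace $\bl_{-J \sharp K}$ by a family of pairings.
By a \textit{Blanchfield form} we mean a pairing $b$ presented by a matrix $A$ over $\Lambda$ with $\det A(1) = \pm 1$, and we write $H_b$ for its module.
A submodule is \textit{pure} if the quotient by it has no $\Z$-torsion.
If $I \subset H_b$ is isotropic, that is, $I \subset I^\perp$, then $b_I$ denotes the induced pairing on $I^\perp/I$.

Let $b$ and $b'$ be Blanchfield forms.
A Blanchfield form $c$ is a \textit{difference from $b$ to $b'$} if $b \oplus c$ has an isotropic submodule $I$ such that
\begin{enumerate}
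\item $I$ meets $H_b$ and $H_c$ trivially, and its projection to $H_c$ is pure;
\item $(b \oplus c)_I$ is isometric to $b'$.
\end{enumerate}
Let $\D(b,b')$ be the set of isometry classes of differences, and put
\[ \D(J,K) = \D(\bl_J, \bl_K), \qquad n(J,K) = \min \{ n(c) ~;~ c \in \D(J,K) \}. \]

The basic examples arise as follows.
A \textit{partial isometry} from $b$ to $b'$ is the graph $P$ of a pairing-preserving isomorphism from a submodule of $H_b$ onto a submodule of $H_{b'}$.
It is isotropic in $-b \oplus b'$.
We call it \textit{pure} if both submodules are pure, and in that case $(-b \oplus b')_P$ is a difference (Proposition~\ref{prop_partial}).

Finally, for a Blanchfield form $c = \lambda(A)$ and $\omega \in S^1$, put $\sigma_c(\omega) = \sign A(\omega) - \sign A(1)$, and let $\eta_c(\omega)$ be the nullity of $A(\omega)$.
For $c = \bl_K$ these are the Levine--Tristram signature and nullity of $K$ \cite[Section 3]{BF15}.
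We define
\begin{gather*}
\mu_\pm(c) = \tfrac12 \max_{\omega \in S^1} \bigl( \eta_c(\omega) \mp \sigma_c(\omega) \bigr), \qquad \mu(c) = \mu_+(c) + \mu_-(c), \\
r(c) = \max_{\m} \dim_{\Lambda/\m} H_c/\m H_c,
\end{gather*}
where $\m$ runs over the maximal ideals of $\Lambda$.
The number $\mu$ is the signature bound of Borodzik and Friedl~\cite{BF14a}, and $r$ is the local version of the Nakanishi index.

\subsection*{The main theorem}

\begin{thm} \label{thm_main1}
Let $J$ and $K$ be arbitrary knots in $S^3$.
\begin{enumerate}
\item We have $d(J,K) \geq n(J,K)$, and there is a knot $K'$ with $\bl_{K'} \cong \bl_K$ and $d(J,K') = n(J,K)$.
\item With both minima taken over $c \in \D(J,K)$,
\[ \min_c \max\{\mu(c), r(c)\} \leq n(J,K) \leq \min_c \max\{\mu(c), r(c)+1\}. \]
\item Let $\varphi \colon \Lambda \to R$ be admissible with $\varphi(\Delta_J\Delta_K) \neq 0$.
If $\varphi(\Delta_J)$ and $\varphi(\Delta_K)$ generate the unit ideal, then $n(J,K) \geq n_\varphi(\bl_{-J \sharp K,\varphi})$.
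If $R$ is a principal ideal domain, then, with no coprimality assumption,
\[ n(J,K) \geq \min_P n_\varphi\bigl( (\bl_{-J \sharp K,\varphi})_P \bigr), \]
where $P$ runs over the partial isometries from $\bl_{J,\varphi}$ to $\bl_{K,\varphi}$.
\end{enumerate}
\end{thm}

Parts (1) and (3) contain \eqref{eq_fks} for every $\varphi$.
By (1), every lower bound for $d(J,K)$ that depends only on $\bl_J$ and $\bl_K$, or equivalently~\cite{Tr73} on the S-equivalence classes of the Seifert matrices, is at most $n(J,K)$.
The upper bound in (2) is the hardest part.
It gives an exact formula whenever the signature term is the larger one.
Put
\[ \mu(J,K) = \min \{ \mu( (\bl_{-J \sharp K})_P ) ~;~ \text{$P$ a pure partial isometry from $\bl_J$ to $\bl_K$} \}. \]

\begin{cor} \label{cor_mu}
For all knots $J$ and $K$,
\[ \mu(J,K) \leq n(J,K) \leq \max\{ \mu(J,K),\, r(\bl_{-J \sharp K}) + 1 \}. \]
\end{cor}

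Let $u_a(K)$ be the \textit{algebraic unknotting number}, the least Gordian distance from $K$ to a knot with Alexander polynomial $1$.

\begin{cor} \label{cor_coprime}
If $\Delta_J \Lambda + \Delta_K \Lambda = \Lambda$ and $c = \bl_{-J \sharp K}$, then $n(J,K) = n(c)$.
This number equals $\mu(c)$ if $\mu(c) > r(c)$, and it is $r(c)$ or $r(c)+1$ otherwise.
In particular, for every knot $K$,
\[ \max\{\mu(\bl_K), r(\bl_K)\} \leq u_a(K) \leq \max\{\mu(\bl_K), r(\bl_K)+1\}. \]
\end{cor}

The error of one is unavoidable.
Both $3_1$ and $7_4$ have $\mu = r = 1$, but $u_a(3_1) = 1$, whereas $u_a(7_4) = 2$ by Lickorish's obstruction~\cite{BF15, Lic85}.
We do not give an algorithm that lists $\D(J,K)$ in general.

When one knot has Alexander polynomial $1$, Theorem~\ref{thm_main1}~(1) is the equality $u_a(K) = n(\bl_K)$ of Borodzik and Friedl~\cite{BF14b, BF15}, which builds on work of Murakami~\cite{Mu90}, Fogel~\cite{F93} and Saeki~\cite{Sa99}.
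Other bounds for pairs from Alexander modules, pairings and signatures are in \cite{BFP16, C19, K12, Liv20}.
Feller and Lewark~\cite{FL18} bound $u_a$ from above by twice the algebraic genus, and Borodzik and Politarczyk~\cite{BP26} recently gave an algorithm deciding whether $u_a = 1$.
We know of no earlier upper bound in terms of $\mu$ and $r$.
Our use of overlattices, and the shape of (2), are modelled on Nikulin's theory of discriminant forms over $\Z$~\cite{N79}.

\subsection*{Applications}

For each $n$ we find knots with $d(J,K) = \mu(J,K) = 2n$ which have the same signature and nullity functions and for which \eqref{eq_fks} gives nothing (Example~\ref{exmp_1}).
We also show that $d(3_1 \sharp 3_1,\, 3_1 \sharp 4_1 \sharp 4_1) = 3$, where the determinants are $9$ and $75$ (Example~\ref{exmp_2}).

The upper bound has a consequence for the topological four-genus $\gtop$.
Let $\hat\sigma(K)$ be the largest absolute value of the Levine--Tristram signature of $K$ away from the roots of $\Delta_K$.

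\begin{cor} \label{cor_torus}
Every torus knot $T$ satisfies $\gtop(T) = u_a(T) = \frac12 \hat\sigma(T)$.
Consequently the ratio of $\gtop(T_{p,q})$ to the Seifert genus tends to $\frac12$ as $p, q \to \infty$.
\end{cor}

Baader, Banfield and Lewark~\cite{BBL20} proved $\gtop = \frac12\hat\sigma$ for torus knots on three strands and suggested that it might hold for all torus knots.
They bounded the limit from above by $\frac{14}{27}$, improving on \cite{BFLL18, Mc19}.
By work of Yanagida~\cite{Y26}, the equality fails for some positive $3$-braid knots.

\subsection*{Organization}

Section~\ref{sec_lattices} relates differences to the operation of adding rows and columns to a hermitian matrix.
Section~\ref{sec_small} constructs small presentation matrices.
In Section~\ref{sec_main} we prove the main theorem in a form that records the signs of the crossing changes.
The corollaries and examples are treated in Section~\ref{sec_app}.

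\subsection*{Convention and notation}

We put $z = (1-t)(1-t^{-1})$, so the fixed ring of the involution on $\Lambda$ is $\Z[z]$, and $z$ maps $S^1$ onto $[0,4]$.
Arguments, as in $f(-1)$, are always values of $t$.
We write $M_\Q = M \otimes_\Z \Q$.
A hermitian matrix $A$ over $\Lambda$ is \textit{standard of type $(n_+,n_-)$} if $A(1)$ is diagonal with $n_+$ entries $1$, $n_-$ entries $-1$ and no others.
The empty matrix is allowed.
The numbers of positive and negative eigenvalues of $A(\omega)$ are $i_\pm(A,\omega)$, so that
\begin{equation} \label{eq_mu}
\mu_\pm(\lambda(A)) = \max_{\omega \in S^1} \bigl( i_\pm(A,1) - i_\pm(A,\omega) \bigr).
\end{equation}
We abbreviate $\mu_\pm(\lambda(A))$ and $r(\lambda(A))$ to $\mu_\pm(A)$ and $r(A)$.
Thus $r(A)$ is the largest corank of $A$ modulo a maximal ideal.

\section{Blanchfield forms and lattices} \label{sec_lattices}

\subsection{Lattices}

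A \textit{lattice} over $R$ is a free module $\Gamma$ of finite rank with an $R$-valued hermitian form $\langle\,,\rangle$ of nonzero determinant.
We use the same letter for a matrix and the lattice it defines.
The dual is $\Gamma^\# = \{ y \in Q\Gamma ~;~ \langle \Gamma, y \rangle \subset R \}$, where $Q\Gamma = Q \otimes_R \Gamma$.
The \textit{boundary} $\partial\Gamma$ is $\Gamma^\#/\Gamma$ with its induced nonsingular $Q/R$-valued pairing, and $\partial A \cong \lambda(A)$.
Over $\Lambda$ we write $\Gamma(1)$ for the integral form $\Gamma/(t-1)\Gamma$.

We collect some elementary facts.
Let $b = \lambda(A)$ be a Blanchfield form.
Adding $(1) \oplus (-1)$ to $A$ makes $A(1)$ odd and indefinite, hence diagonalizable, so $b$ has a standard presentation.
Since $\det A(1) = \pm 1$, the element $1-t$ acts invertibly on $H_b$.
For the same reason $\det A$ is nonzero modulo every prime number, so neither $H_b$ nor the module $(\det A)^{-1}\Lambda/\Lambda$, in which $b$ takes values, has $\Z$-torsion.
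Orthogonal complements in $H_b$ are therefore pure and can be computed over the principal ideal domain $\Lambda_\Q$.
In particular $P^{\perp\perp} = P$ for pure $P$.

The ring $\Lambda$ is regular of dimension two, and each maximal ideal contains a prime number.
By the Auslander--Buchsbaum formula, a finitely generated $\Lambda$-module without $\Z$-torsion has projective dimension at most one.
Finitely generated projective $\Lambda$-modules are free~\cite{Sw78}.
Hence \emph{a pure submodule of a free $\Lambda$-module of finite rank is free}.

\begin{lem} \label{lem_over}
Let $\Gamma$ be a lattice over $\Lambda$ with $\Gamma(1)$ unimodular, and let $I \subset \partial\Gamma$ be pure and isotropic.
Then the preimage $\Gamma_I \subset \Gamma^\#$ of $I$ is a lattice, $\Gamma(1) \to \Gamma_I(1)$ is an isometry, $\partial\Gamma_I = (\partial\Gamma)_I$, and $r(\partial\Gamma_I) \leq r(\partial\Gamma)$.
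\end{lem}

\begin{proof}
The module $\Gamma_I$ is pure in $\Gamma^\#$, hence free.
Its form is $\Lambda$-valued because $I$ is isotropic, and its dual is the preimage of $I^\perp$.
The Gram matrices satisfy $A = T^* A_I T$, where $T$ is the matrix of the inclusion.
So $\det T(1) = \pm 1$, and modulo any maximal ideal the rank of $A_I$ is at least that of $A$.
\end{proof}

\begin{lem} \label{lem_mu}
The functions $\sigma_c$ and $\eta_c$, and hence $\mu_\pm(c)$, depend only on the isometry class of $c_\Q$.
\end{lem}

\begin{proof}
Suppose that $A$ and $A'$ have isometric boundaries over $\Lambda_\Q$.
The preimage of the graph of an isometry is a unimodular lattice $U \supset A \oplus (-A')$ over $\Lambda_\Q$.
Each of $A$ and $-A'$ is saturated in $U$, hence a direct summand as a module.
Thus $A(\omega)$ and $-A'(\omega)$ are orthogonal subspaces of complementary dimensions in the nondegenerate space $U(\omega)$.
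They therefore have the same radical, and $\sign A(\omega) - \sign A'(\omega) = \sign U(\omega)$, which is independent of $\omega$.
\end{proof}

\subsection{Borderings}

A \textit{bordering of type $(n_+,n_-)$} of a standard matrix $A$ is a standard matrix
\begin{equation} \label{eq_border}
B = \begin{pmatrix} A & X \\ X^* & C \end{pmatrix}
\end{equation}
in which $C$ has type $(n_+,n_-)$.
We write $b \xrightarrow{n_+,\,n_-} b'$ if there are such $A$ and $B$ presenting $b$ and $b'$.

\begin{lem} \label{lem_border}
Let $A \subset B$ be lattices over $\Lambda$ with $B/A$ free.
Suppose that $A(1)$ is unimodular and that its orthogonal complement in $B(1)$ is isometric to $(1)^{n_+} \oplus (-1)^{n_-}$.
Then every standard matrix presenting $\partial A$ has a bordering of type $(n_+,n_-)$ presenting $\partial B$.
\end{lem}

\begin{proof}
Extend a basis of $A$ and write $B$ in block form as in \eqref{eq_border}.
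Put $b = \lambda(A)$, $n = n_+ + n_-$ and $L = C - X^*A^{-1}X$.
The matrix $L(1)$ represents the orthogonal complement of $A(1)$, so we may assume that it is diagonal of the given type.
Let $x_1, \dots, x_n \in H_b$ be the classes of the columns of $X$.
The map $(v,w) \mapsto ([v],\, w - X^*A^{-1}v)$ sends $\Lambda^N \oplus \Lambda^n$ onto
\[ G = \{ (h,\xi) \in H_b \oplus Q^n ~;~ \xi_i \equiv -b(x_i,h) \bmod \Lambda \text{ for all } i \}. \]
Its kernel is spanned by the first $N$ columns of $B$, and it sends the other columns to the elements $(x_i, Le_i)$.
By the block formula for $B^{-1}$, the pairing $\lambda(B)$ corresponds to $b(h,h') + \xi^*L^{-1}\xi'$ on the quotient of $G$ by these elements.
So $\lambda(B)$ is determined by $b$, the $x_i$ and $L$.

Now let $A'$ be standard with $\lambda(A') \cong b$, and represent the $x_i$ by the columns of a matrix $X'$.
As $1-t$ is invertible on $H_b$, we can arrange $X'(1) = 0$.
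Then $C' = L + X'^*A'^{-1}X'$ has entries in $\Lambda$ and $C'(1) = L(1)$, so $X'$ and $C'$ give the required bordering.
\end{proof}

It follows that arrows can be composed, their types being added, and that $0 \xrightarrow{n_+,\,n_-} b$ if and only if $b$ has a standard presentation of type $(n_+,n_-)$.
Arrows can also be reversed:
\begin{equation} \label{eq_reverse}
b \xrightarrow{n_+,\,n_-} b' \quad \Longrightarrow \quad b' \xrightarrow{n_-,\,n_+} b.
\end{equation}
To see this, apply Lemma~\ref{lem_border} to the inclusion of $B$ in
\[ \begin{pmatrix} A & X & 0 \\ X^* & C & 1 \\ 0 & 1 & 0 \end{pmatrix} \cong A \oplus \begin{pmatrix} C & 1 \\ 1 & 0 \end{pmatrix}, \]
where the orthogonal complement of $B(1)$ is $-C(1)$.

\subsection{Differences}

\begin{prop} \label{prop_dictionary}
We have $b \xrightarrow{n_+,\,n_-} b'$ if and only if some $c \in \D(b,b')$ has a standard presentation of type $(n_+,n_-)$.
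\end{prop}

\begin{proof}
Let $B$ be a bordering of $A$ realizing the arrow, and let $\Gamma$ be the orthogonal complement of $A$ in $B$.
It is pure, hence free.
After inverting $\det A$ we have $B = A \oplus \Gamma$.
Since $\det A(1) = \pm1$, this gives $B(1) = A(1) \oplus \Gamma(1)$, so $\Gamma$ has a standard Gram matrix of type $(n_+,n_-)$.
The submodule $I = B/(A \oplus \Gamma)$ of $\partial A \oplus \partial\Gamma$ is isotropic, and $I^\perp/I = \partial B$.
It meets both summands trivially, because $B \cap QA = A$ and $B \cap Q\Gamma = \Gamma$.
The orthogonal projection $\pi_\Gamma(B) \cong B/A$ is free and contains $\Gamma$.
Thus $\Gamma^\#/\pi_\Gamma(B)$ has a square presentation matrix whose determinant divides $\det \Gamma$, so it has no $\Z$-torsion.
Hence $\partial\Gamma \in \D(b,b')$.

Conversely, let $A$ and $\Gamma$ be standard presentations of $b$ and $c$, let $I$ be as in the definition of a difference, and let $Y \subset H_c$ be its projection.
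As $I$ is the graph of a homomorphism from the pure submodule $Y$ to $H_b$, it is pure.
By Lemma~\ref{lem_over}, the lattice $B = (A \oplus \Gamma)_I$ has $\partial B \cong b'$ and $B(1) = A(1) \oplus \Gamma(1)$.
Since $I \cap H_b = 0$, the quotient $B/A$ is isomorphic to the preimage of $Y$ in $\Gamma^\#$, which is pure and so free.
Now Lemma~\ref{lem_border} applies.
\end{proof}

\begin{lem} \label{lem_coefficients}
Let $B$ be a bordering of $A$ by $n$ rows and columns, and let $\varphi \colon \Lambda \to R$ be admissible with $\varphi(\det A \det B) \neq 0$.
Regard $A \subset B$ as lattices over $R$.
Then
\[ P = \{ ([y],[y]) ~;~ y \in QA \cap B^\# \} \]
is a partial isometry from $\partial A$ to $\partial B$, and it is pure if $\varphi = \mathrm{id}$.

Suppose further that $R$ is a principal ideal domain, or that $\varphi(\det A)$ and $\varphi(\det B)$ generate the unit ideal; in the second case $P = 0$.
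Then the orthogonal complement $\Gamma$ of $A$ in $B$ is a lattice of rank $n$ with $\partial\Gamma \cong (-\partial A \oplus \partial B)_P$, and $n_\varphi(\partial\Gamma) \leq n$.
\end{lem}

\begin{proof}
We have $QA \cap B^\# \subset A^\#$ and $QA \cap B = A$, so $P$ is a partial isometry.
Let $\varphi = \mathrm{id}$ and let $k$ be a nonzero integer.
An element $a \in Q$ with $ka \in \Lambda$ and $(\det A \det B) a \in \Lambda$ lies in $\Lambda$, by Gauss's lemma.
If $y \in A^\#$ and $ky \in B^\#$, we apply this to $\langle B, y \rangle$ and get $y \in B^\#$.
If $y \in B^\#$ and $ky \in QA + B$, we apply it to the last $n$ coordinates and get $y \in (QA \cap B^\#) + B$.
So $P$ is pure.

Let $\pi_A$ and $\pi_\Gamma$ be the orthogonal projections of $QB = QA \oplus Q\Gamma$.
Since $A$ is a direct summand of the module $B$, we have $\pi_A(B^\#) = A^\#$.
We claim that $\Gamma$ is a direct summand too.
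This is clear over a principal ideal domain.
In the second case, the cokernel of $\pi_A \colon B \to A^\#$ is annihilated by both determinants, so this map is a split surjection with kernel $\Gamma$.
Thus $\Gamma$ is projective, hence free by admissibility, and $\pi_\Gamma(B^\#) = \Gamma^\#$.
Modulo $\varphi(t)-1$ it is a summand of rank $n$ orthogonal to $A$, so it is the span of the last $n$ basis vectors.
This gives $n_\varphi(\partial\Gamma) \leq n$.

Define $\psi \colon B^\# \to -\partial A \oplus \partial B$ by $\psi(y) = ([\pi_A y],[y])$.
A pair $([a],[y])$ is orthogonal to $\im\psi$ exactly when $y - a \in B$, so $(\im\psi)^\perp = P$.
Over a principal ideal domain this yields $\im\psi = P^\perp$.
In the second case $\im\psi$ maps onto two summands with comaximal annihilators, so it is everything and $P = 0$.
Next, $\ker\psi = A \oplus \Gamma$, so
\[ \psi^{-1}(P) = (QA \cap B^\#) \oplus \Gamma = B^\# \cap \pi_\Gamma^{-1}(\Gamma). \]
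Therefore $\psi(y) \mapsto [\pi_\Gamma y]$ induces an isomorphism $P^\perp/P \to \Gamma^\#/\Gamma$.
It is an isometry because $\langle y,y' \rangle - \langle \pi_A y, \pi_A y' \rangle = \langle \pi_\Gamma y, \pi_\Gamma y' \rangle$.
\end{proof}

\begin{prop} \label{prop_partial}
Let $b$ and $b'$ be Blanchfield forms.
\begin{enumerate}
\item If $P$ is a pure partial isometry from $b$ to $b'$, then $(-b \oplus b')_P \in \D(b,b')$.
\item Every $c \in \D(b,b')$ is isometric over $\Lambda_\Q$ to a form as in \textup{(1)}.
\item If the orders of $H_b$ and $H_{b'}$ generate the unit ideal, then $\D(b,b') = \{-b \oplus b'\}$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $P$ be the graph of $\theta \colon P_1 \to P_2$.
It is a pure submodule, so $c = (-b \oplus b')_P$ is a Blanchfield form by Lemma~\ref{lem_over}.
Put
\[ I = \{ (x, [x,0]) ~;~ x \in P_1^\perp \} \subset H_b \oplus H_c. \]
This is isotropic and meets both summands trivially.
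Its projection to $H_c$ is the kernel of $P^\perp/P \to H_{b'}/P_2$, so it is pure.
An element $(h,[h_1,h'])$ lies in $I^\perp$ if and only if $h - h_1 \in P_1^{\perp\perp} = P_1$.
So the elements of $I^\perp$ can be written uniquely as $(h,[h,h'])$ with $(h,h') \in P^\perp$.
Sending such an element to $h'$ preserves the pairings and has kernel $I$.
It remains to see that every $h' \in H_{b'}$ occurs.
The homomorphism $x \mapsto b'(h',\theta x)$ on $P_1$ extends to $H_b$, because
$\ext^1_\Lambda(H_b/P_1, Q/\Lambda) \cong \ext^2_\Lambda(H_b/P_1,\Lambda) = 0$.
The extension is $b(h,\cdot)$ for some $h$, and then $(h,h') \in P^\perp$.
This proves (1).

Given $c \in \D(b,b')$, form $A \oplus \Gamma \subset B$ as in the second half of the proof of Proposition~\ref{prop_dictionary}.
In a suitable basis $B$ is a bordering of $A$, and $\Gamma$ is the whole orthogonal complement of $A$ because $I \cap H_c = 0$.
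The submodule $P$ of Lemma~\ref{lem_coefficients} is compatible with localization.
Applying that lemma over $\Lambda$ and over $\Lambda_\Q$ gives (2) and (3).
\end{proof}

\section{Small presentations of Blanchfield forms} \label{sec_small}

\subsection{An existence result}

If $b$ has a standard presentation of type $(n_+,n_-)$, then $n_\pm \geq \mu_\pm(b)$ by \eqref{eq_mu}, and $n_+ + n_- \geq r(b)$.
The following near converse is the source of all our upper bounds.

\begin{prop} \label{prop_small}
Let $b$ be a Blanchfield form.
If $n_+ \geq \mu_+(b)$, $n_- \geq \mu_-(b)$ and $n_+ + n_- \geq r(b)+1$, then $b$ has a standard presentation of type $(n_+,n_-)$.
\end{prop}

The idea is that one new row and column can lower $\mu$ and $r$ at the same time.
When a single step remains, the Hasse norm theorem gives a $1 \times 1$ presentation over $\Lambda_\Q$.
This need not exist over $\Lambda$, but its denominators can be placed at primes where they do no harm.

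\subsection{Proof of Proposition~\ref{prop_small}}

Put $n = n_+ + n_-$.
In the next three lemmas we assume the hypotheses of the proposition, and also $n \geq 2$ and $n_+ \geq 1$.
Fix a standard presentation $A$ of $b$, and put $H = H_b$, $\Delta = \det A \in \Z[z]$ and $r_\m = \dim H/\m H$.
We say that elements of $H$ vanish, or are independent, \textit{at $\m$} if this holds in $H/\m H$.
The first lemma is a basic element argument in the style of Eisenbud and Evans~\cite{EE73}.

\begin{lem} \label{lem_basic}
There is $x \in H$ which vanishes at only finitely many maximal ideals $\m \ni \Delta$, all of which satisfy $r_\m = 1$ and $t+1 \notin \m$.
\end{lem}

\begin{proof}
Let $\p$ be the ideal generated by an irreducible factor of $\Delta$.
The rank of a matrix modulo a maximal ideal $\m \supset \p$ is at most its rank modulo $\p$, with equality for all but finitely many $\m$.
Choose $\m_\p \supset \p$ at which equality holds for $A$.
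Appending columns to $A$, we see that elements which are independent at $\m_\p$ are independent at all but finitely many $\m \supset \p$.
Let $T_0$ consist of the $\m_\p$ and of the maximal ideals containing $\Delta$ and $t+1$.
This set is finite because $\Delta(-1)$ is odd.

We now use the Chinese remainder theorem three times.
Choose $x_0$ nonzero on $T_0$.
The set $T_1$ of those $\m \ni \Delta$ at which $x_0$ vanishes is finite.
Choose $x_1$ nonzero on $T_1$ and independent of $x_0$ at each $\m \in T_0$ with $r_\m \geq 2$.
The set $T_2$ of those $\m$ with $r_\m \geq 2$ at which $x_0$ and $x_1$ are dependent is finite.
Choose $a \in \Lambda$ congruent to $1$ on $T_1$ and to $0$ on $(T_0 \cup T_2) \setminus T_1$.
Then $x = x_0 + ax_1$ is nonzero on $T_0$ and at every $\m$ with $r_\m \geq 2$, which proves the lemma.
\end{proof}

Fix such an $x$.
Let $S$ consist of the ideals $\m \ni \Delta$ at which $x$ vanishes, together with their conjugates $\bar\m$.
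Let $k$ be the product of their residue characteristics.

\begin{lem} \label{lem_step}
The matrix $A$ has a bordering $B$ of type $(0,1)$ with
\[ \mu_+(B) \leq n_+ - 1, \qquad \mu_-(B) \leq n_-, \qquad r(B) \leq \max\{r(A)-1,\, 1\}. \]
If $n = 2$, we can arrange in addition that
\begin{enumerate}
\item $\det B$ is squarefree and prime to $\Delta$ in $\Q[z]$;
\item $|\det B(-1)|$ is a prime number $q$ not dividing $k$;
\item every maximal ideal containing $\Delta$ and $\det B$ belongs to $S$.
\end{enumerate}
\end{lem}

\begin{proof}
The sets
\[ Z_\pm = \{ \omega \in S^1 ~;~ i_\pm(A,\omega) \leq i_\pm(A,1) - n_\pm \} \]
are closed and invariant under conjugation.
By \eqref{eq_mu} the defining inequality is an equality on $Z_\pm$.
At a point of $Z_+ \cap Z_-$ the nullity of $A$ would be $n > r(A)$, so the two sets are disjoint.
By Weierstrass approximation and clearing denominators, there is $s_1 \in \Z[z]$ which is positive on $Z_+$, negative on $Z_-$ and nonzero at $t=-1$.

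Represent $x$ by a column $v$ with $v(1) = 0$.
For $s_0 \in \Z[z]$ and an integer $M \geq 0$, put
\[ B_M = \begin{pmatrix} A & v \\ v^* & -1 + z(s_0 + Mks_1) \end{pmatrix}, \qquad g = kzs_1\Delta. \]
Then $\det B_M = \det B_0 + Mg$.

We first choose $s_0$.
Modulo a maximal ideal $\m$ the following hold.
\begin{enumerate}
\item[(a)] If $\Delta \in \m$ and $\m \notin S$, then $B_M$ has corank $r_\m - 1$.
Indeed, $x$ is nonzero at $\m$ and at $\bar\m$, so $v$ is outside the column space of $A$ and $v^*$ is outside its row space.
\item[(b)] If $\Delta \notin \m$, then $B_M$ has corank at most $1$.
\item[(c)] For any $\m$, the corank of $B_0$ exceeds $r_\m$ for at most one residue class of $s_0$.
Indeed, $B_0$ is invertible if $z \in \m$.
Otherwise we use that at most one value of the corner entry makes the ranks of $B_0$ and $A$ equal.
\end{enumerate}
Let $T$ consist of the ideals $(p,t+1)$ for the primes $p \mid g(-1)$ and, for each nonconstant irreducible factor of $g$ in $\Z[z]$, one maximal ideal outside $S$ containing that factor.
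Then $T \cap S = \emptyset$.
The maximal ideals lying over $\m \cap \Z[z]$ are $\m$ and $\bar\m$, and a hermitian matrix has the same corank at both.
By (c) and the Chinese remainder theorem in $\Z[z]$, we can choose $s_0$ so that $B_0$ has corank at most $r_\m$ at each $\m \in S \cup T$.
For $\m \in S$ we have $r_\m = 1$ and $B_M \equiv B_0$.
Together with (a) and (b), this gives $r(B_M) \leq \max\{r(A)-1,1\}$ for all $M$.

We next show that the bounds on $\mu_\pm$ hold for all large $M$.
As $B_M(1) = A(1) \oplus (-1)$, they say that
\begin{equation} \label{eq_inertia}
i_\pm(B_M,\omega) > i_\pm(A,1) - n_\pm \quad \text{for all $\omega \in S^1$}.
\end{equation}
This is automatic outside $Z_\pm$.
Let $V_M \subset Z_\pm$ be the set where it holds.
It is open in $Z_\pm$, and it grows with $M$ since $\pm zs_1 \geq 0$ on $Z_\pm$.
By compactness it suffices to show that each $\omega \in Z_\pm$ lies in some $V_M$.
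The point $1$ is not in $Z_+$, and if it is in $Z_-$, then \eqref{eq_inertia} holds there for all $M$.
If $\omega \neq 1$ and $\Delta(\omega) \neq 0$, then the Schur complement of $A(\omega)$ in $B_M(\omega)$ tends to $\pm\infty$, and we are done.
If $\Delta(\omega) = 0$, then the kernel of evaluation at $\omega$ lies in infinitely many maximal ideals, and (a) applies to almost all of them.
So the rank of $B_M(\omega)$ exceeds that of $A(\omega)$ by two, and both $i_+$ and $i_-$ increase by one.

Finally, let $n = 2$, so that $r(A) \leq 1$.
Then (a) gives (3).
By (a) and the choice of $s_0$, no ideal in $T$ contains $\det B_0$.
Hence $\det B_0$ and $g$ are coprime in $\Q[z]$, and their values at $-1$ are coprime integers.
In particular $\det B_M$ is prime to $\Delta$.
It has a multiple root only if $-M$ is one of the finitely many critical values of the nonconstant rational function $\det B_0/g$.
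By Dirichlet's theorem, $|\det B_M(-1)|$ is prime for infinitely many $M$.
A sufficiently large such $M$ satisfies all the requirements.
\end{proof}

Let $n = 2$ and fix $B$ as in Lemma~\ref{lem_step}.
Put $\delta = 1$ if $(n_+,n_-) = (2,0)$, and $\delta = -1$ if $(n_+,n_-) = (1,1)$.
Let $f = \pm\det B$ with $f(1) = \delta$, let $\cO = \Lambda/f\Lambda$, and let $H'$ be the module of $\lambda(B)$.
Then $h = f \cdot \lambda(B)$ is an $\cO$-valued hermitian form on $H'$.
The existence of a rational solution in the next lemma is closely related to \cite[Theorem 1.3]{BP26}, where the Hasse norm theorem is applied to cyclic Alexander modules.
We also need to control the denominator.

\begin{lem} \label{lem_norm}
There are $y \in H'_\Q$ and a positive integer $j$ prime to $k$ such that $h(y,y) = 1$ and $jy \in H'$.
\end{lem}

\begin{proof}
Since $r(B) \leq 1$, the $\cO$-module $H'$ is locally free of rank one, and the adjugate of $B$ is nonzero modulo every maximal ideal.
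So the values of $h$ generate the unit ideal.
The ring $F = \Q[z]/(f)$ is a product of number fields, and
\[ E = \cO_\Q = F[t]/(t^2 - (2-z)t + 1) \]
is a quadratic algebra whose discriminant $z(z-4)$ is invertible in $F$.
Let $e \in H'$ be the class of the last basis vector, and let $\ell = \det B/\Delta$ be the Schur complement.
Then $u = h(e,e) = f/\ell = \pm\Delta$ is a unit of $F$.
So $e$ is a basis of $H'_\Q$ over $E$, and $h(y,y) = 1$ is solvable exactly when $u$ is a norm from $E$.
We check this locally.

The only archimedean places of $F$ that do not split in $E$ correspond to roots $\omega_0 \in S^1$ of $f$.
Where $f(\omega) \neq 0$, the bounds on $\mu_\pm(B)$ show that $i_-(B,\omega) - i_-(B,1)$ is $0$ or $\delta$, and it is $0$ exactly when $f(\omega)$ has sign $\delta$.
Thus $i_-(B,\omega)$ takes the smaller of its two possible values exactly where $f > 0$.
Near $\omega_0$ the matrix $A$ is nonsingular and $\ell$ changes sign, so both values occur, the smaller one where $\ell > 0$.
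Hence $u(\omega_0) > 0$, and $u$ is a norm at this place.

Let $p$ be a prime.
By Hensel's lemma, $f = f_1f_2$ in $\Z_p[z]$, with $f_1$ monic and $f_2$ congruent to a nonzero constant modulo $p$.
Accordingly $\Z_p[z]/(f)$ is a product of complete local rings, finite and free over $\Z_p$, and of $p$-adic fields in which $|z| > 1$.
Over the fields, $t^2 - (2-z)t + 1$ splits by its Newton polygon, so $h$ represents $1$.
Let $C$ be one of the local factors.
Since $f(1) = \pm1$ and $f(-1) = \pm q$, the element $z(z-4)$ is a unit of $C$, unless $p = q$ and the maximal ideal of $C$ is $(q,z-4)$.
Apart from that exception, $\cO \otimes_{\Z[z]} C$ is a quadratic \'etale $C$-algebra.
Over it $H'$ becomes free on an element $y_0$ with $h(y_0,y_0) \in C^\times$.
Every unit of $C$ is a norm, as this is true over the finite residue field and lifts by Hensel's lemma.
So $h$ represents $1$ over $C$.

We have shown that $h(y,y) = 1$ has a solution $y_p \in H' \otimes \Z_p$ for every $p \neq q$, and that $u$ is a norm at all places not arising from the exceptional factor $C$.
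For that factor $C/(z-4) = \Z/q$, so $C$ is a discrete valuation ring and accounts for a single place.
By Hilbert reciprocity $u$ is a norm there too.
The Hasse norm theorem, applied to each factor of $F$, gives a solution $y_1 \in H'_\Q$.

By Hilbert's Theorem 90, $y_p = (a_p/\bar a_p) y_1$ with $a_p \in (E \otimes \Q_p)^\times$.
The subgroup $H' \otimes \Z_p$ is open in $H' \otimes \Q_p$.
Choose $a \in E^\times$ sufficiently close to $a_p$ for all $p \mid k$, recalling that $q \nmid k$.
Then $y = (a/\bar a) y_1$ is a solution lying in $H' \otimes \Z_p$ for all these $p$.
Its order $j$ in $H'_\Q/H'$ is therefore prime to $k$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop_small}]
By \eqref{eq_reverse} the conclusion is equivalent to $b \xrightarrow{n_-,\,n_+} 0$.
We use induction on $n$.
If $n = 1$, then $r(b) = 0$, so $b = 0$ and the claim is clear.
Let $n \geq 2$.
Replacing $b$ by $-b$ and exchanging $n_+$ with $n_-$ if necessary, we may assume that $n_+ \geq 1$.
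Lemma~\ref{lem_step} gives $b \xrightarrow{0,\,1} \lambda(B)$.
If $n \geq 3$, then $r(B) \leq n-2$, so $\lambda(B) \xrightarrow{n_-,\,n_+-1} 0$ by induction, and we compose the two arrows.

Let $n = 2$, and take $y$ and $j$ from Lemma~\ref{lem_norm}.
The boundary of $B \oplus (-f)$ has module $H' \oplus \cO$.
Let $I$ be the intersection of this module with $E \cdot (y,1)$.
It is pure, and $I_\Q$ is isotropic of half the total dimension over $\Q$, so $I^\perp = I$.
By Lemma~\ref{lem_over}, the lattice $U = (B \oplus (-f))_I$ satisfies
\[ \partial U = 0, \qquad U(1) = A(1) \oplus (-1) \oplus (-\delta). \]
The form $(-1) \oplus (-\delta)$ has type $(n_-,n_+)$.
By Lemma~\ref{lem_border} it remains to prove that $U/A$ is projective, that is, that $A/\m A \to U/\m U$ is injective for every maximal ideal $\m$.

If $\Delta \notin \m$, this holds because the Gram matrix of $A$ is invertible modulo $\m$.
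If $f \notin \m$, then $B/\m B \to U/\m U$ is injective for the same reason, and $A$ is a direct summand of $B$.
Otherwise $\m \in S$ by Lemma~\ref{lem_step}~(3), so $k \in \m$ and $j \notin \m$.
As $I \cap H' = 0$, the last coordinate embeds $U/B$ in $f^{-1}\Lambda$.
As $(jy,j) \in I$, the image contains $jf^{-1}$.
So $(U/B)_\m = f^{-1}\Lambda_\m$ is free, and $B_\m$, hence also $A_\m$, is a direct summand of $U_\m$.
\end{proof}

\section{Proof of the main theorem} \label{sec_main}

A \textit{crossing disk} for a knot is an embedded disk meeting it transversely in two points of opposite signs.
A crossing change is the same thing as $\pm1$-surgery on the boundary of such a disk.
As in \cite{FKS22}, it is \textit{positive} if the coefficient is $+1$, in which case a negative crossing becomes positive, and \textit{negative} otherwise.
We deduce Theorem~\ref{thm_main1} from the following signed version.

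\begin{thm} \label{thm_main2}
For a knot $J$, a Blanchfield form $b'$ and integers $n_\pm \geq 0$, the following are equivalent:
\begin{enumerate}
\item Some sequence of $n_+$ positive and $n_-$ negative crossing changes takes $J$ to a knot with Blanchfield pairing $b'$.
\item $\bl_J \xrightarrow{n_+,\,n_-} b'$.
\item Some $c \in \D(\bl_J,b')$ has a standard presentation of type $(n_+,n_-)$.
\end{enumerate}
They imply that some $c \in \D(\bl_J,b')$ satisfies $\mu_\pm(c) \leq n_\pm$ and $r(c) \leq n_+ + n_-$.
Conversely, they hold if some $c \in \D(\bl_J,b')$ satisfies $\mu_\pm(c) \leq n_\pm$ and $r(c) < n_+ + n_-$.
\end{thm}

A \textit{surgery description} of $J$ consists of an unknot $O$ and a $\pm1$-framed unlink $\gamma = \gamma_1 \cup \dots \cup \gamma_N$ of $S^3$, disjoint from $O$, such that each $\gamma_i$ has linking number zero with $O$ and surgery on $\gamma$ turns $O$ into $J$.
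The equivariant linking matrix $A$ of lifts of the $\gamma_i$ to the infinite cyclic cover of $S^3 \setminus O$ is standard.
It represents the twisted intersection pairing, modulo the boundary, of the trace of the surgery.
This trace is a cobordism from $S^1 \times S^2$ to the $0$-surgery on $J$ with fundamental group $\Z$, and by \cite[Proposition 3.1]{FKS22} the intersection pairing of such a cobordism presents the Blanchfield pairing of its boundary.
That is,
\begin{equation} \label{eq_presents}
\lambda(\varphi(A)) \cong \bl_{J,\varphi}
\end{equation}
for all admissible $\varphi$ with $\varphi(\Delta_J) \neq 0$, including $\varphi = \mathrm{id}$.
The pairing $\lambda(\varphi(A))$ is obtained from $\lambda(A)$, which takes values in $\Delta_J^{-1}\Lambda/\Lambda$, by tensoring with $R$.
So \eqref{eq_presents} holds for every matrix $A$ presenting $\bl_J$.

\begin{proof}[Proof of Theorem~\ref{thm_main2}]
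Proposition~\ref{prop_dictionary} gives the equivalence of (2) and (3).
The last two assertions then follow from Proposition~\ref{prop_small} and the remark preceding it.

Assume (1).
Put a sequence of crossing changes from the unknot to $J$ in front of the given one.
Crossing disks are thin neighborhoods of arcs, so by general position all the changes can be performed along disjoint disks.
Their boundaries form a surgery description of the last knot, with a sublink describing $J$.
The equivariant linking matrices give (2).

Assume (2).
The leading principal submatrices of a bordering are standard, so it suffices to treat a single new row and column.
Choose a surgery description $(O,\gamma)$ of $J$, with matrix $A$.
By Lemma~\ref{lem_border}, $b'$ is presented by
\begin{equation} \label{eq_target}
\begin{pmatrix} A & v \\ v^* & \epsilon + zs \end{pmatrix}, \qquad v \in (1-t)\Lambda^N, \quad s \in \Z[z],
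\end{equation}
where $\epsilon = \pm 1$ is the prescribed sign.
We realize this matrix by clasping moves, as in the classical realization of Alexander polynomials by knots of unknotting number one~\cite{Ko79}.

Let $D$ be a crossing disk for $O$, disjoint from $\gamma$, made of two small meridional disks joined by a thin band.
We always give $\partial D$ the framing $\epsilon$.
Start with adjacent disks and a short untwisted band.
Then $\partial D$ is split from $O \cup \gamma$, and $\gamma \cup \partial D$ has the matrix \eqref{eq_target} with $v = 0$ and $s = 0$.
For any band, the two edges of the band on one lift of $\partial D$ run in opposite directions and differ by the deck transformation $t^{\pm1}$.
Counting crossings in the cover, we obtain the following moves.
\begin{enumerate}
\item[(a)] Pushing a finger of the band through $\gamma_i$ adds $\pm t^m(1-t)$ to the $i$-th entry of $v$, and leaves $s$ and the other entries unchanged.
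\item[(b)] Pushing a finger of the band through the band itself adds $\pm(1-t)(1-t^{-1})(t^m + t^{-m})$ to the corner entry, and leaves $v$ unchanged.
\item[(c)] Inserting a full twist in the band adds $\pm(2 - t - t^{-1})$ to the corner entry, and leaves $v$ unchanged.
\end{enumerate}
Any $m \in \Z$ is obtained by winding the finger around $O$, and either sign by the choice of the clasp or twist.
Hence every $v$ and $s$ as in \eqref{eq_target} can be reached.
Throughout, $D$ remains embedded and disjoint from $\gamma$.
So $\gamma \cup \partial D$ is a surgery description of a knot $K'$ with $\bl_{K'} \cong b'$, and $D$ survives the surgery on $\gamma$ as a crossing disk for $J$.
Thus $K'$ arises from $J$ by one crossing change of sign $\epsilon$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_main1}]
Parts (1) and (2) follow from Theorem~\ref{thm_main2} with $b' = \bl_K$ by minimizing $n_+ + n_-$.
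For (3), take a standard presentation of $\bl_J$ with a bordering by $n(J,K)$ rows and columns that presents $\bl_K$, and apply \eqref{eq_presents} and Lemma~\ref{lem_coefficients}.
\end{proof}

\section{Applications and examples} \label{sec_app}

\subsection{Proofs of the corollaries}

\begin{proof}[Proof of Corollary~\ref{cor_mu}]
By Proposition~\ref{prop_partial}~(2) and Lemma~\ref{lem_mu}, every $c \in \D(J,K)$ has $\mu(c) \geq \mu(J,K)$.
If $P$ attains the minimum defining $\mu(J,K)$, then $c = (\bl_{-J \sharp K})_P$ is a difference by Proposition~\ref{prop_partial}~(1), and $r(c) \leq r(\bl_{-J \sharp K})$ by Lemma~\ref{lem_over}.
Now apply Theorem~\ref{thm_main1}~(2).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor_coprime}]
By Proposition~\ref{prop_partial}~(3), the only difference is $\bl_{-J \sharp K}$, so Theorem~\ref{thm_main1}~(2) gives the first two claims.
By Theorem~\ref{thm_main1}~(1), $u_a(K) = n(K,O)$ for the unknot $O$.
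The last claim follows, since $\mu$ and $r$ do not change when a form is negated.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor_torus}]
Every knot satisfies $\frac12\hat\sigma \leq \gtop \leq u_a$.
For the first inequality see \cite{P17}.
The second is \cite[Proposition 4.1]{Sa99}, and rests on Freedman's theorem that knots with Alexander polynomial $1$ are topologically slice.
It remains to show that $u_a(T) \leq \frac12\hat\sigma(T)$.
This is clear for the unknot and the trefoils.
After mirroring, let $T = T_{p,q}$ with $2 \leq p < q$ and $(p,q) \neq (2,3)$, and put $b = \bl_T$.

The Alexander module of $T$ is cyclic, so $r(b) = 1$.
A positive knot is obtained from the unknot by positive crossing changes, so $\mu_-(b) = 0$.
The roots of $\Delta_T$ are simple, so at a root $i_+$ equals the smaller of its values on the two sides.
Hence $\mu(b) = \frac12\hat\sigma(T)$, and Corollary~\ref{cor_coprime} gives
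\[ u_a(T) \leq \max\{ \tfrac12\hat\sigma(T),\, 2 \}. \]

Let $\Sigma$ be the set of numbers $i/p + j/q$ with $0<i<p$ and $0<j<q$.
For $0<\theta<1$ with $\Delta_T(e^{2\pi\sqrt{-1}\,\theta}) \neq 0$, Litherland's formula~\cite{Lit79} reads
\[ \sigma_b(e^{2\pi\sqrt{-1}\,\theta}) = |\Sigma| - 2\,|\Sigma \cap (\theta,\theta+1)|. \]
The set $\Sigma$ is symmetric about $1$, and modulo $1$ it consists of the fractions $m/pq$ with $p \nmid m$ and $q \nmid m$.
For $\theta$ just below $\min\Sigma = (p+q)/pq$, the signature is therefore $-2$ times the number of such $m$ with $0 < m < p+q$.
We can take $m = 1, 2$ if $p \geq 3$, and $m = 1, 3$ if $p = 2$.
So $\hat\sigma(T) \geq 4$, and the equalities follow.

Comparing lattice points with areas in the same formula gives the signature as $-2\theta(1-\theta)pq + O(p+q)$, uniformly in $\theta$.
Thus $\gtop(T) = pq/4 + O(p+q)$, while the Seifert genus is $(p-1)(q-1)/2$.
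\end{proof}

\subsection{Examples}

\begin{exmp} \label{exmp_1}
The polynomials $\Phi = 1-z$ and $\Psi = 1-2z$ have simple roots on $S^1$.
Put $f = \Phi^2\Psi^4$ and $g = \Phi^4\Psi^2$.
By Theorem~\ref{thm_main2} there are knots $J_0$ and $K_0$ of unknotting number one whose Blanchfield pairings are presented by $(f)$ and $(g)$.
Let $J$ and $K$ be the connected sums of $n$ copies of $J_0$ and of $K_0$.
These knots have the same signature and the same nullity at every point of $S^1$, and their Alexander modules have the same dimension at every maximal ideal.
The hypothesis of \eqref{eq_fks} forces $\varphi(\Phi\Psi)$ to be a unit, and then the bound there is $0$.
We claim that
\[ d(J,K) = \mu(J,K) = 2n. \]

Clearly $d(J,K) \leq 2n$.
Let $P$ be a pure partial isometry, let $\Gamma = (-f)^n \oplus (g)^n$, and let $\omega$ be a root of $\Phi$.
If $(a,a') \in \Gamma_P \subset Q^n \oplus Q^n$, then the classes of $a$ and $a'$ modulo $\Lambda^n$ have the same annihilator.
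So $a$ and $a'$ have poles of the same order $e \geq 0$ at $\omega$.
If $e \geq 1$, the two terms of
\[ -f\, a^*a + g\, a'^*a' \in \Lambda \]
have orders exactly $2-2e$ and $4-2e$ at $\omega$, because $a^*a$ and $a'^*a'$ are sums of squared absolute values on $S^1$.
Hence $e \leq 1$, the second term vanishes at $\omega$, and the sum is nonpositive there.
As $\Q(\omega)$ is dense in $\C$, we get $i_+(\Gamma_P,\omega) = 0$.
Since $i_+(\Gamma_P,1) = n$, this shows that $\mu_+(\partial\Gamma_P) \geq n$.
At a root of $\Psi$ the same argument gives $\mu_-(\partial\Gamma_P) \geq n$.
So $\mu(J,K) \geq 2n$, and the claim follows from Corollary~\ref{cor_mu} and Theorem~\ref{thm_main1}~(1).
\end{exmp}

\begin{exmp} \label{exmp_2}
Let $L$ be any knot whose determinant is prime to $5$, and put $J = 3_1 \sharp L$ and $K = 4_1 \sharp 4_1 \sharp L$.
We claim that $d(J,K) = 3$.
For trivial $L$ this is an example of \cite{FKS22}.

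Three crossing changes suffice.
Suppose that $d(J,K) \leq 2$, and apply Theorem~\ref{thm_main1}~(3) to $\varphi \colon \Lambda \to \Z$, $t \mapsto -1$.
We obtain a partial isometry $P$ and a symmetric integral matrix $C$ of size at most $2$ presenting $(\bl_{-J \sharp K,\varphi})_P$.
The order of $P$ divides $\det(J)$, so it is prime to $5$.
Hence the $5$-primary part of $\lambda(C)$ is the sum of two equal forms on $\Z/5$, and its discriminant is a square modulo $5$.
It follows that $C = 5C'$ for an integral $2 \times 2$ matrix $C'$ whose determinant is a square modulo $5$.
But comparing orders gives $\det C' = \pm 3\,(\det(L)/|P|)^2$, and $\pm 3$ are not squares modulo $5$.
This contradiction proves the claim.
\end{exmp}

\begin{thebibliography}{BFLL18}

\bibitem[BBL20]{BBL20} S.~Baader, I.~Banfield and L.~Lewark,
\textit{Untwisting 3-strand torus knots},
Bull.\ London Math.\ Soc.\ \textbf{52} (2020), 429--436.

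\bibitem[BFLL18]{BFLL18} S.~Baader, P.~Feller, L.~Lewark and L.~Liechti,
\textit{On the topological 4-genus of torus knots},
Trans.\ Amer.\ Math.\ Soc.\ \textbf{370} (2018), 2639--2656.

\bibitem[BF14a]{BF14a} M.~Borodzik and S.~Friedl,
\textit{The unknotting number and classical invariants II},
Glasg.\ Math.\ J.\ \textbf{56} (2014), 657--680.

\bibitem[BF14b]{BF14b} M.~Borodzik and S.~Friedl,
\textit{On the algebraic unknotting number},
Trans.\ London Math.\ Soc.\ \textbf{1} (2014), 57--84.

\bibitem[BF15]{BF15} M.~Borodzik and S.~Friedl,
\textit{The unknotting number and classical invariants I},
Algebr.\ Geom.\ Topol.\ \textbf{15} (2015), 85--135.

\bibitem[BFP16]{BFP16} M.~Borodzik, S.~Friedl and M.~Powell,
\textit{Blanchfield forms and Gordian distance},
J.\ Math.\ Soc.\ Japan \textbf{68} (2016), 1047--1080.

\bibitem[BP26]{BP26} M.~Borodzik and W.~Politarczyk,
\textit{Norm groups of orders and the algebraic unknotting number},
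arXiv:2611.34200.

\bibitem[C19]{C19} J.~Chen,
\textit{Algebraic Gordian distance},
J.\ Knot Theory Ramifications \textbf{28} (2019), 1950024.

\bibitem[EE73]{EE73} D.~Eisenbud and E.~G.~Evans, Jr.,
\textit{Generating modules efficiently: theorems from algebraic K-theory},
J.\ Algebra \textbf{27} (1973), 278--305.

\bibitem[FL18]{FL18} P.~Feller and L.~Lewark,
\textit{On classical upper bounds for slice genera},
Selecta Math.\ \textbf{24} (2018), 4885--4916.

\bibitem[F93]{F93} M.~E.~Fogel,
\textit{The algebraic unknotting number},
Ph.D.\ thesis, University of California, Berkeley, 1993.

\bibitem[FKS22]{FKS22} S.~Friedl, T.~Kitayama and M.~Suzuki,
\textit{Blanchfield pairings and Gordian distance},
arXiv:2208.13327.

\bibitem[K12]{K12} A.~Kawauchi,
\textit{On the Alexander polynomials of knots with Gordian distance one},
Topology Appl.\ \textbf{159} (2012), 948--958.

\bibitem[Ko79]{Ko79} H.~Kondo,
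\textit{Knots of unknotting number 1 and their Alexander polynomials},
Osaka J.\ Math.\ \textbf{16} (1979), 551--559.

\bibitem[Lic85]{Lic85} W.~B.~R.~Lickorish,
\textit{The unknotting number of a classical knot},
Contemp.\ Math.\ \textbf{44} (1985), 117--121.

\bibitem[Lit79]{Lit79} R.~A.~Litherland,
\textit{Signatures of iterated torus knots},
Lecture Notes in Math.\ \textbf{722}, Springer, 1979, 71--84.

\bibitem[Liv20]{Liv20} C.~Livingston,
\textit{Signature invariants related to the unknotting number},
Pacific J.\ Math.\ \textbf{305} (2020), 229--250.

\bibitem[Mc19]{Mc19} D.~McCoy,
\textit{Null-homologous twisting and the algebraic genus},
arXiv:1908.04043.

\bibitem[Mu90]{Mu90} H.~Murakami,
\textit{Algebraic unknotting operation},
Questions Answers Gen.\ Topology \textbf{8} (1990), 283--292.

\bibitem[N79]{N79} V.~V.~Nikulin,
\textit{Integral symmetric bilinear forms and some of their applications},
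Izv.\ Akad.\ Nauk SSSR Ser.\ Mat.\ \textbf{43} (1979), 111--177.

\bibitem[P17]{P17} M.~Powell,
\textit{The four-genus of a link, Levine--Tristram signatures and satellites},
J.\ Knot Theory Ramifications \textbf{26} (2017), 1740008.

\bibitem[Sa99]{Sa99} O.~Saeki,
\textit{On algebraic unknotting numbers of knots},
Tokyo J.\ Math.\ \textbf{22} (1999), 425--443.

\bibitem[Sw78]{Sw78} R.~G.~Swan,
\textit{Projective modules over Laurent polynomial rings},
Trans.\ Amer.\ Math.\ Soc.\ \textbf{237} (1978), 111--120.

\bibitem[Tr73]{Tr73} H.~F.~Trotter,
\textit{On S-equivalence of Seifert matrices},
Invent.\ Math.\ \textbf{20} (1973), 173--207.

\bibitem[Y26]{Y26} K.~Yanagida,
\textit{Blanchfield pairings from the Burau representation and the topological slice genus of positive 3-braid knots},
arXiv:2612.02280.

\end{thebibliography}

\end{document}
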